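\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\M}{\mathcal M}
\newcommand{\ee}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\tn}[1]{{\left\vert\kern-0.25ex\left\vert\kern-0.25ex\left\vert #1
\right\vert\kern-0.25ex\right\vert\kern-0.25ex\right\vert}}

\title[Lipschitz extension between Banach lattices]{The Nonlinear Maurey
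Extension Theorem and Its Converse for Banach Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) and \(Y\) be infinite-dimensional Banach lattices, with \(Y\) of
finite cotype. We prove that \(Y\)-valued Lipschitz maps on subsets of \(X\)
extend to \(X\), with bounded loss in the Lipschitz constant, if and only if
\(X\) has type \(2\) and \(Y\) has cotype \(2\). For such \(Y\) and every
\(q\geq2\), we also prove that Rademacher cotype \(q\), metric Markov cotype
\(q\), and the extension property for \(2/q\)-H\"older maps on Hilbert space
are equivalent. For lattice targets of finite cotype, this settles the problem
of Johnson and Lindenstrauss on a Lipschitz form of Maurey's theorem and a
question of Chang, Naor, and Ren. The extensions come from the cubic cut
smoothing of Cheng, Wang, and Xiang, applied pointwise in the lattice. The
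converse comes from truncating Rademacher sums at their square function.
\end{abstract}

\maketitle

\section{Introduction and main results}

All Banach spaces in this paper are real, and \(\eps\) denotes a uniformly
distributed point of \(\{-1,1\}^n\). A Banach space has type \(2\),
respectively cotype \(q\in[2,\infty)\), if for some \(C<\infty\) all its finite
sequences satisfy
\[
 \E\Big\|\sum_{j=1}^n\eps_jx_j\Big\|
 \leq C\Big(\sum_{j=1}^n\norm{x_j}^2\Big)^{1/2},
 \quad\text{respectively}\quad
 \Big(\sum_{j=1}^n\norm{x_j}^q\Big)^{1/q}
 \leq C\,\E\Big\|\sum_{j=1}^n\eps_jx_j\Big\|.
\]
It has finite cotype if it has cotype \(q\) for some \(q<\infty\). Maurey's
extension theorem \cite{Maurey1974} says that if \(X\) has type \(2\) and \(Y\)
has cotype \(2\), then every bounded linear operator from a subspace of \(X\)
into \(Y\) extends to \(X\). Johnson and Lindenstrauss \cite{JL1984} asked for
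a version of this theorem for Lipschitz maps.

For a metric space \(\M\), a Banach space \(Y\), and \(0<\theta\leq1\), let
\(\ee_\theta(\M,Y)\in[0,\infty]\) be the infimum of those \(C\) such that every
\(\theta\)-H\"older map from a subset of \(\M\) into \(Y\) extends to \(\M\),
with its H\"older constant multiplied by at most \(C\). We write
\(\ee(\M,Y)=\ee_1(\M,Y)\).

Ball \cite{Ball1992} approached the problem through two invariants, which we
state in the form given in \cite{MN2013}. Let \((Z_k)_{k\geq0}\) range over the
stationary reversible Markov chains on finite sets \(V\), and let \(t\in\N\).
The Markov type \(p\) constant \(M_p(\M)\) is the least \(M\) such that every
\(f:V\to\M\) satisfies
\[
 \E\,d\big(f(Z_t),f(Z_0)\big)^p\leq M^pt\,\E\,d\big(f(Z_1),f(Z_0)\big)^p.
\]
The metric Markov cotype \(q\) constant \(N_q(Y)\) is the infimum of those
\(N\) such that for every \(f:V\to Y\) there is \(g:V\to Y\) with
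\begin{equation}\label{eq:Markov-cotype}
 \E\norm{f(Z_0)-g(Z_0)}^q+t\,\E\norm{g(Z_1)-g(Z_0)}^q
 \leq\frac{N^q}{t}\sum_{s=1}^t\E\norm{f(Z_s)-f(Z_0)}^q.
\end{equation}
A space has the property in question when the constant is finite.

By the work of Ball and of Naor, Peres, Schramm, and Sheffield
\cite{Ball1992,NPSS2006}, we have \(\ee(X,Y)<\infty\) whenever the modulus of
smoothness of \(X\) and the modulus of convexity of \(Y\) have power type
\(2\). Cotype \(2\) alone is not a sufficient assumption on the target: Kalton
\cite{Kalton2012} found a subspace \(Y\) of \(L_1\) with
\(\ee(\ell_2,Y)=\infty\). The case of \(L_1\) itself, asked about by Ball, was
resolved in 2026. Naor \cite{Naor2026} proved that \(\ee(\ell_2,L_1)<\infty\),
and a preprint of OpenAI \cite{OpenAI2026} proves that \(\ell_1\) has metric
Markov cotype \(2\). In the other direction, \(\ee(L_p,\ell_2)=\infty\) for
\(p<2\) \cite{JL1984}, and \(\ee(\ell_2,L_q)=\infty\) for \(2<q<\infty\)
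\cite{Naor2001}. Chang, Naor, and Ren asked for a characterization of the
targets \(Y\) with \(\ee(\ell_2,Y)<\infty\); see \cite[Question~26]{CNR} and
the introduction of \cite{Naor2026}.

We solve both problems for Banach lattices of finite cotype, a class that
contains, after renorming, every space of finite cotype with an unconditional
basis. The hypotheses of Maurey's theorem turn out to be necessary as well as
sufficient.

\begin{theorem}\label{thm:pairs}
Let \(X\) and \(Y\) be infinite-dimensional Banach lattices, and assume that
\(Y\) has finite cotype. The following are equivalent.
\begin{enumerate}
\item[(a)] \(X\) has type \(2\) and \(Y\) has cotype \(2\).
\item[(b)] \(\ee(X,Y)<\infty\).
\item[(c)] Every bounded uniformly continuous map from \(X\) to \(Y\) is a
uniform limit of Lipschitz maps.
\end{enumerate}
\end{theorem}

Some restriction on \(Y\) is needed in each direction. Kalton's example shows
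this for (a)\(\Rightarrow\)(b), and the identity \(\ee(X,\ell_\infty)=1\) shows
it for (b)\(\Rightarrow\)(a).

The condition on the target comes from a statement that holds at every
exponent. For a nonzero Banach lattice \(Y\) and \(2\leq q<\infty\), let
\(K_q(Y)\in[1,\infty]\) be the least \(K\) such that all finite sequences in
\(Y\) satisfy
\begin{equation}\label{eq:Kq}
 \Big(\sum_{j=1}^n\norm{y_j}^q\Big)^{1/q}
 \leq K\,\Big\|\Big(\sum_{j=1}^ny_j^2\Big)^{1/2}\Big\|.
\end{equation}

\begin{theorem}\label{thm:cotype}
Let \(Y\) be a nonzero Banach lattice of finite cotype, and let
\(2\leq q<\infty\). The following are equivalent.
\begin{enumerate}
\item[(i)] \(Y\) has cotype \(q\).
\item[(ii)] \(Y\) has metric Markov cotype \(q\).
\item[(iii)] \(\ee_{2/q}(\ell_2,Y)<\infty\).
\item[(iv)] Every bounded uniformly continuous map from \(\ell_2\) to \(Y\) is
a uniform limit of \(2/q\)-H\"older maps.
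\end{enumerate}
Moreover,
\begin{equation}\label{eq:main-bound}
 N_q(Y)\leq22K_q(Y).
\end{equation}
\end{theorem}

For example, the real Hardy space \(H^1\) has cotype \(2\) and an unconditional
basis \cite{Maurey1980}, so \(\ee(\ell_2,H^1)<\infty\). On the other hand, the
Lorentz space \(L_{2,1}\) has cotype \(q\) for every \(q>2\) but not cotype
\(2\) \cite{Creekmore1981}. Hence \(\ee_\theta(\ell_2,L_{2,1})\) is finite for
every \(\theta<1\) and infinite for \(\theta=1\).

\begin{corollary}\label{cor:consequences}
There is a universal constant \(C\) with the following properties.
\begin{enumerate}
\item[(1)] If \(Y\) is a nonzero Banach lattice of cotype \(q\), \(\M\) is a
metric space with at least two points, and \(1\leq p\leq q\), then
\[
 \ee_{p/q}(\M,Y)\leq C\,M_p(\M)^{p/q}K_q(Y).
\]
\item[(2)] \(\ee(L_r,L_p)\leq C\sqrt r\) whenever \(1\leq p\leq2\leq r<\infty\).
\item[(3)] A Banach lattice \(Y\) of finite cotype satisfies
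\(\ee(Y,Y)<\infty\) if and only if it is isomorphic to a Hilbert space.
\end{enumerate}
\end{corollary}

Part (2) removes the factor \(\sqrt{\log r}\) from
\cite[Corollary~8]{Naor2026}, as Naor suspected to be possible; its case
\(p=1\) can also be derived from \cite{OpenAI2026}. Part (3) says that the
isomorphic form of Kirszbraun's theorem holds for no other lattice of finite
cotype.

Here is an outline of the proofs. In their work on sharp metric cotype, Cheng,
Wang, and Xiang \cite{CWX2026} smooth an \(L_1\)-valued map by splitting it into
cuts, averaging each cut, and composing the average with the cubic
\(P(s)=3s^2-2s^3\). (For later work on sharp metric cotype, see
\cite{JLW2026,Wang2026}.) The norm of a general lattice is not a sum of cut
metrics. However, at each point of a function representation of the lattice,
the values of the map are real numbers, and these can be split into threshold
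cuts. We apply their construction there. Because \(P'\) vanishes at \(0\) and
\(1\), the change in the smoothed value is bounded pointwise by a product of two
Hilbert norms. After a renorming, this product is controlled by the midpoint
defect of a convex function. Summing the defects along a martingale gives
\eqref{eq:main-bound}.

For the converse, we truncate a Rademacher sum at a multiple of its square
function. This defines a bounded H\"older map with constants independent of the
number of terms. If the map has a Lipschitz approximation, then the Rademacher
coefficients of that approximation recover the terms of the sum up to a small
error, and the cotype or type inequality follows. A linear converse to Maurey's
theorem for lattices was studied by Casazza and Nielsen \cite{CN2003}. The use
of H\"older maps between balls as obstructions to extension appears in
\cite{Naor2001}; see also \cite[Chapter~2]{BL2000}.

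Both halves of the argument use the order structure. We do not characterize the
targets that have no lattice structure or no finite cotype, so the question of
Chang, Naor, and Ren remains open for those.

Section~\ref{sec:smoothing} contains the smoothing estimates.
Section~\ref{sec:proofs} derives the extension bounds, constructs the
obstructions, and combines the two.

\section{Nonlinear cut smoothing in Banach lattices}\label{sec:smoothing}

After collecting the facts about lattices that we need, we define the smoothed
average of finitely many vectors and estimate its increments along a
martingale.

\subsection{Lattice preliminaries}

The following results are in \cite[Sections~1.b--1.f]{LT1979}. Here \(Y\) is a
Banach lattice.

\begin{enumerate}
\item[(L1)] If \(u\in Y\) is positive and nonzero, then the ideal
\(I_u=\{y:|y|\leq cu\text{ for some }c\}\) can be identified, as a vector
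lattice, with a space \(C(\Omega)\), where \(\Omega\) is compact and \(u\)
becomes the constant \(1\). Expressions such as \((\sum_j|y_j|^r)^{1/r}\) may be
computed pointwise in any such ideal containing the \(y_j\).

\item[(L2)] One always has
\(\|(\sum_jy_j^2)^{1/2}\|\leq\sqrt2\,\E\|\sum_j\eps_jy_j\|\). If \(Y\) has
finite cotype, the reverse inequality holds up to a constant depending on
\(Y\). Consequently, \(Y\) has cotype \(q\) if and only if \(K_q(Y)<\infty\).

\item[(L3)] If \(Y\) has finite cotype, then there is a contractive projection
from \(Y^{**}\) onto \(Y\). Moreover, \(Y\) is \(r\)-concave for some
\(r\in[2,\infty)\): there is \(M<\infty\) such that
\((\sum_j\norm{y_j}^r)^{1/r}\leq M\|(\sum_j|y_j|^r)^{1/r}\|\) for all finite
sequences.

\item[(L4)] If \(Y\) has type \(2\), then it has an equivalent norm whose
modulus of smoothness has power type \(2\).
\end{enumerate}

For the rest of this section we fix \(2\leq q<\infty\) and a Banach lattice
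\(Y\) with \(K=K_q(Y)<\infty\). The next lemma is a renorming of the kind used
by Figiel and Johnson \cite{FJ1974}.

\begin{lemma}\label{lem:renorming}
There is a lattice norm \(\tn{\cdot}\) on \(Y\) such that
\(\norm{x}\leq\tn{x}\leq K\norm{x}\) and
\begin{equation}\label{eq:renorming}
 \tn{x}^q+\norm{y}^q\leq\tn{(x^2+y^2)^{1/2}}^q
 \qquad(x,y\in Y).
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
 \tn{x}=\sup\Big\{\Big(\sum_{j=1}^n\norm{y_j}^q\Big)^{1/q}:
 n\in\N,\ \Big(\sum_{j=1}^ny_j^2\Big)^{1/2}\leq|x|\Big\}.
\]
This quantity is homogeneous and is an increasing function of \(|x|\). The
choice \(y_1=x\) and \eqref{eq:Kq} give the comparison with \(\norm{x}\).
Appending \(y\) to a sequence that is admissible for \(x\) produces one that is
admissible for \((x^2+y^2)^{1/2}\). This proves \eqref{eq:renorming}.

It suffices to check the triangle inequality for nonzero \(x,x'\geq0\). Let
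\((y_j)\) be admissible for \(x+x'\). In \(I_{x+x'}=C(\Omega)\) we have
\(x+x'=1\) and \(\sum_jy_j^2\leq1\). Thus \(y_j=xy_j+x'y_j\), with pointwise
products, and the sequences \((xy_j)\) and \((x'y_j)\) are admissible for \(x\)
and \(x'\), respectively. Minkowski's inequality gives
\((\sum_j\norm{y_j}^q)^{1/q}\leq\tn{x}+\tn{x'}\).
\end{proof}

\subsection{Cut averages}

Let \(V\) be a finite set and let \(f:V\to Y\) be a map that is not identically
zero. We identify the ideal generated by \(\sum_{i\in V}|f(i)|\) with
\(C(\Omega)\), and keep this identification throughout the section. In
particular, products of elements of \(C(\Omega)\) are regarded as elements of
\(Y\). For \(\omega\in\Omega\) and \(a\in\R\), consider the cut
\[
 A_{\omega,a}=\{i\in V:f(i)(\omega)>a\}.
\]
As in \cite{CWX2026}, let \(P(s)=3s^2-2s^3\). For \(s,s'\in[0,1]\) we have
\begin{equation}\label{eq:cubic}
 P(1-s)=1-P(s),\qquad
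 0\leq P(s)\leq\tfrac98s,\qquad
 |P(s)-P(s')|\leq3(s+s')|s-s'|.
\end{equation}
The second property holds because the maximum of \(3s-2s^2\) is \(9/8\). The
third follows by integrating \(0\leq P'(s)\leq6s\).

For a probability measure \(\pi\) on \(V\), define
\begin{equation}\label{eq:def-B}
 B(\pi)(\omega)=\int_\R
 \Big(P\big(\pi(A_{\omega,a})\big)-\1_{\{a<0\}}\Big)\,da
 \qquad(\omega\in\Omega).
\end{equation}
The integrand is bounded and vanishes for large \(|a|\). Since
\(|P'|\leq3/2\) on \([0,1]\),
\[
 |B(\pi)(\omega)-B(\pi)(\omega')|
 \leq\frac32\sum_{i\in V}\pi(i)\,|f(i)(\omega)-f(i)(\omega')|.
\]
Hence \(B(\pi)\in C(\Omega)\subseteq Y\). For a point mass,
\eqref{eq:def-B} gives \(B(\delta_i)=f(i)\).

To estimate \(B\), choose a base point \(o\in V\); note that \(B\) does not
depend on this choice. Set
\[
 v_\pi(\omega,a)=\sum_{i\in V}\pi(i)\,
 \big|\1_{A_{\omega,a}}(i)-\1_{A_{\omega,a}}(o)\big|\in[0,1].
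\]
As a function of \(a\), the absolute value in this formula is the indicator of
an interval with endpoints \(f(i)(\omega)\) and \(f(o)(\omega)\). Therefore
\(\omega\mapsto v_\pi(\omega,\cdot)\) is a continuous map from \(\Omega\) to
\(L_2(\R)\). For any such continuous map \(v\), define \([v]\in C(\Omega)\) by
\([v](\omega)=\norm{v(\omega,\cdot)}_{L_2(\R)}\). In this notation,
\begin{equation}\label{eq:point-mass}
 [v_{\delta_i}]^2=|f(i)-f(o)|\qquad(i\in V).
\end{equation}

\begin{lemma}\label{lem:pointwise}
For all probability measures \(\pi,\rho\) on \(V\), the following inequalities
hold in \(Y\):
\begin{align}
 |B(\pi)-f(o)|&\leq\frac98\sum_{i\in V}\pi(i)\,|f(i)-f(o)|,
 \label{eq:approximation}\\
 |B(\pi)-B(\rho)|&\leq3\,[v_\pi+v_\rho]\,[v_\pi-v_\rho].
 \label{eq:increment}
\end{align}
\end{lemma}

\begin{proof}
Fix \(\omega\) and write \(z=f(o)(\omega)\). Since
\(z=\int_\R(\1_{\{a<z\}}-\1_{\{a<0\}})\,da\),
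\[
 B(\pi)(\omega)-z=\int_\R
 \Big(P\big(\pi(A_{\omega,a})\big)-\1_{\{a<z\}}\Big)\,da.
\]
If \(a\geq z\), then \(o\notin A_{\omega,a}\) and
\(\pi(A_{\omega,a})=v_\pi(\omega,a)\). If \(a<z\), then \(o\in A_{\omega,a}\)
and \(\pi(A_{\omega,a})=1-v_\pi(\omega,a)\). The symmetry in \eqref{eq:cubic}
therefore gives
\[
 B(\pi)(\omega)-z
 =\int_z^\infty P\big(v_\pi(\omega,a)\big)\,da
 -\int_{-\infty}^zP\big(v_\pi(\omega,a)\big)\,da.
\]
The bound \(P(s)\leq9s/8\) now yields \eqref{eq:approximation}, because
\(\int_\R v_\pi(\omega,a)\,da=\sum_i\pi(i)|f(i)(\omega)-z|\). Subtracting the
same formula for \(\rho\) and using the last part of \eqref{eq:cubic}, we get
\[
 |B(\pi)(\omega)-B(\rho)(\omega)|
 \leq3\int_\R(v_\pi+v_\rho)(\omega,a)\,|v_\pi-v_\rho|(\omega,a)\,da.
\]
The Cauchy--Schwarz inequality gives \eqref{eq:increment}.
\end{proof}

\subsection{A martingale estimate}

With \(f\) and \(o\) as above, define
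\[
 \Psi(\pi)=\tn{[v_\pi]^2}^q.
\]
The map \(\pi\mapsto v_\pi\) is affine, so \(\pi\mapsto[v_\pi]^2(\omega)\) is
convex for every \(\omega\). The function \(\tn{\cdot}^q\) is convex, and it is
increasing on the positive cone. Hence \(\Psi\) is convex. The increments of
\(B\) give a lower bound for its midpoint defect.

\begin{lemma}\label{lem:midpoint}
For all probability measures \(\pi,\rho\) on \(V\),
\[
 \Psi\Big(\frac{\pi+\rho}2\Big)+9^{-q}\norm{B(\pi)-B(\rho)}^q
 \leq\frac{\Psi(\pi)+\Psi(\rho)}2.
\]
\end{lemma}

\begin{proof}
Put
\[
 \alpha=\tfrac12[v_\pi+v_\rho],\qquad
 \beta=\tfrac12[v_\pi-v_\rho],\qquad
 y=\tfrac19\big(B(\pi)-B(\rho)\big).
\]
By \eqref{eq:increment}, \(|y|\leq\frac43\alpha\beta\leq\sqrt2\,\alpha\beta\).
Together with the parallelogram identity in \(L_2(\R)\), this gives
\[
 (\alpha^4+y^2)^{1/2}\leq\alpha^2+\beta^2
 =\frac{[v_\pi]^2+[v_\rho]^2}2.
\]
We apply \eqref{eq:renorming} with \(x=\alpha^2\) and then use the convexity of
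\(\tn{\cdot}^q\):
\[
 \tn{\alpha^2}^q+\norm{y}^q
 \leq\tn{\frac{[v_\pi]^2+[v_\rho]^2}2}^q
 \leq\frac{\Psi(\pi)+\Psi(\rho)}2.
\]
Finally, \(\tn{\alpha^2}^q=\Psi((\pi+\rho)/2)\).
\end{proof}

The passage from midpoints to martingales follows Pisier \cite{Pisier1975}.

\begin{lemma}\label{lem:martingale}
Let \(\pi_0,\ldots,\pi_t\) be a martingale with values in the probability
measures on \(V\). Suppose that \(\pi_t=\delta_I\) for a random element \(I\) of
\(V\). Then, for every \(o\in V\),
\[
 \sum_{k=1}^t\E\norm{B(\pi_k)-B(\pi_{k-1})}^q
 \leq(9K)^q\,\E\norm{f(I)-f(o)}^q.
\]
\end{lemma}

\begin{proof}
The conditional expectation of \((\pi_k+\pi_{k-1})/2\), given the past at time
\(k-1\), is \(\pi_{k-1}\). By Jensen's inequality,
\(\E\Psi((\pi_k+\pi_{k-1})/2)\geq\E\Psi(\pi_{k-1})\). Thus
Lemma~\ref{lem:midpoint} implies
\[
 9^{-q}\,\E\norm{B(\pi_k)-B(\pi_{k-1})}^q
 \leq\tfrac12\big(\E\Psi(\pi_k)-\E\Psi(\pi_{k-1})\big).
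\]
The right-hand sides sum to at most \(\E\Psi(\delta_I)\). By
\eqref{eq:point-mass} and Lemma~\ref{lem:renorming}, we have
\(\Psi(\delta_I)\leq K^q\norm{f(I)-f(o)}^q\).
\end{proof}

\begin{remark}
When \(Y=L_1\) and \(q=2\), the function \(\Psi\) is the fourth power of a
Hilbert norm. We claim nothing new in that case, for which we refer to
\cite{OpenAI2026}. The square root encoding \eqref{eq:point-mass} and the
product bound \eqref{eq:increment} are also close in spirit to Naor's
de-H\"oldering factorization \cite{Naor2026}. For a general lattice, the
encoding doubles the concavity exponent, so one cannot simply quote a
martingale inequality in the encoding space. Lemma~\ref{lem:midpoint} avoids
this loss by controlling the product \(\alpha\beta\) rather than \(\beta\).
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

We begin with \eqref{eq:main-bound} and the extension estimate that it implies.
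Next we show that approximation by Lipschitz or H\"older maps forces the type
and cotype conditions. The last subsection assembles the equivalences.

\subsection{The upper bound}

The averaging over time in the next proof is that of Mendel and Naor
\cite{MN2013}.

\begin{proof}[Proof of \eqref{eq:main-bound}]
We may assume that \(K=K_q(Y)\) is finite. Fix a stationary reversible chain
\((Z_k)\) on \(V\) with transition matrix \(Q\), a time \(t\in\N\), and a map
\(f:V\to Y\) that is not identically zero. For a \(Y\)-valued random variable
\(W\), write \(\norm{W}_{L_q}=(\E\norm{W}^q)^{1/q}\). Put
\[
 D_s=\norm{f(Z_s)-f(Z_0)}_{L_q},\qquad
 D=\Big(\frac1t\sum_{s=1}^tD_s^q\Big)^{1/q}.
\]
Stationarity gives \(D_t\leq D_s+D_{t-s}\) for \(1\leq s\leq t\). Averaging over
\(s\) and using \(D_0=0\), we obtain \(D_t\leq2D\).

Define
\[
 g_s(i)=B\big(Q^s(i,\cdot)\big),\qquad g=\frac1t\sum_{s=0}^{t-1}g_s.
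\]
In particular, \(g_0=f\). By \eqref{eq:approximation} with \(o=i\) and Jensen's
inequality,
\begin{equation}\label{eq:gs-close}
 \norm{g_s(Z_0)-f(Z_0)}_{L_q}\leq\tfrac98D_s.
\end{equation}
It follows that \(\norm{g(Z_0)-f(Z_0)}_{L_q}\leq\frac98D\).

Conditionally on \(Z_0=o\), the measures \(\pi_k=Q^{t-k}(Z_k,\cdot)\),
\(0\leq k\leq t\), form a martingale. It ends at \(\pi_t=\delta_{Z_t}\), and
\(B(\pi_k)=g_{t-k}(Z_k)\). Apply Lemma~\ref{lem:martingale} and average over
\(o\). Since \((Z_{k-1},Z_k)\) has the same law as \((Z_0,Z_1)\), the result is
\begin{equation}\label{eq:gs-increments}
 \sum_{s=0}^{t-1}\E\norm{g_s(Z_1)-g_{s+1}(Z_0)}^q\leq(9KD_t)^q.
\end{equation}
Now write
\[
 g(Z_1)-g(Z_0)
 =\frac1t\sum_{s=0}^{t-1}\big(g_s(Z_1)-g_{s+1}(Z_0)\big)
 +\frac1t\big(g_t(Z_0)-f(Z_0)\big).
\]
By convexity and \eqref{eq:gs-increments}, the first term has \(L_q\) norm at
most \(9KD_tt^{-1/q}\). By \eqref{eq:gs-close}, the second has \(L_q\) norm at
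most \(9D_t/(8t)\). Hence
\[
 \norm{g(Z_0)-f(Z_0)}_{L_q}+t^{1/q}\norm{g(Z_1)-g(Z_0)}_{L_q}
 \leq\Big(\frac98+18K+\frac94\Big)D\leq22KD.
\]
This implies \eqref{eq:Markov-cotype} with \(N=22K\).
\end{proof}

We use Ball's extension theorem \cite{Ball1992} in the form given in
\cite[Theorem~1.11]{MN2013} and the discussion following it: there is a
universal constant \(C_0\) such that, for every metric space \(\M\), every
Banach space \(Y\), and \(q\geq1\),
\[
 \text{each \(1\)-Lipschitz map from a subset of \(\M\) into \(Y\)}
\]
has a \(Y^{**}\)-valued extension to \(\M\) with Lipschitz constant at most
\(C_0M_q(\M)N_q(Y)\), provided that these two constants are finite.

For \(1\leq p\leq q\), the definition of Markov type shows that
\(M_q(\M,d^{p/q})\leq M_p(\M,d)^{p/q}\). If \(Y\) is a lattice of finite cotype,
we may compose the extension with the projection from (L3). Thus
\begin{equation}\label{eq:extension}
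 \ee_{p/q}(\M,Y)\leq C_0\,M_p(\M)^{p/q}N_q(Y).
\end{equation}
Every metric space has \(M_1\leq1\) by the triangle inequality. In particular,
if \(Y\) is a lattice of cotype \(q\), then (L2) and \eqref{eq:main-bound} give
\begin{equation}\label{eq:any-source}
 \ee_{1/q}(\M,Y)<\infty\qquad\text{for every metric space }\M.
\end{equation}

\subsection{Lower-bound constructions}

Let \(X\) be a nonzero Banach space, let \(Y\) be a nonzero Banach lattice of
finite cotype, and let \(0<\theta\leq1\). We say that \((X,Y)\) has property
\((\mathrm A_\theta)\) if every bounded uniformly continuous map from \(X\) to
\(Y\) is a uniform limit of \(\theta\)-H\"older maps. The first lemma is
standard.

\begin{lemma}\label{lem:net}
If \(\ee_\theta(X,Y)<\infty\), then \((X,Y)\) has property
\((\mathrm A_\theta)\).
\end{lemma}

\begin{proof}
Let \(\phi:X\to Y\) be bounded and uniformly continuous, with modulus of
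continuity \(m\). For \(0<\delta<1\), put
\[
 \kappa(\delta)=\sup_{t\geq\delta}m(t)\Big(\frac\delta t\Big)^\theta
 \leq\max\Big\{m(\sqrt\delta),\ \delta^{\theta/2}\sup_tm(t)\Big\}.
\]
On a maximal \(\delta\)-separated subset of \(X\), the map \(\phi\) is
\(\theta\)-H\"older with constant \(\kappa(\delta)\delta^{-\theta}\). Fix
\(C>\ee_\theta(X,Y)\), and extend this restriction to a map \(g\) on \(X\) with
constant \(C\kappa(\delta)\delta^{-\theta}\). Every point is within \(\delta\)
of the separated set, so \(\norm{g-\phi}\leq C\kappa(\delta)+m(\delta)\)
everywhere. This bound tends to \(0\) with \(\delta\).
\end{proof}

Property \((\mathrm A_\theta)\) automatically holds with uniform constants.

\begin{lemma}\label{lem:uniform}
Suppose that \((X,Y)\) has property \((\mathrm A_\theta)\). For all
\(\gamma\in(0,1]\) and \(b,\eta>0\) there is \(L<\infty\) with the following
property. Let \(F\subseteq X\) be finite, and let \(\phi:F\to Y\) be bounded by
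\(b\) and \(\gamma\)-H\"older with constant \(b\). Then there is \(g:F\to Y\)
that is \(\theta\)-H\"older with constant \(L\) and satisfies
\(\norm{g-\phi}\leq\eta\) on \(F\).
\end{lemma}

\begin{proof}
Otherwise, for each \(k\in\N\) there is a pair \((F_k,\phi_k)\) for which the
conclusion fails with \(L=k\). Translate the sets \(F_k\) so that any two of
them are at distance at least \(1\), and let \(\phi\) be the map on their union
that equals \(\phi_k\) on \(F_k\). Choose \(q\geq\max\{2,1/\gamma\}\) such that
\(Y\) has cotype \(q\). Considering separately the distances below and above
\(1\), we see that \(\phi\) is \(1/q\)-H\"older with constant \(2b\).

By \eqref{eq:any-source}, \(\phi\) has a H\"older extension to \(X\). Composing
with the radial retraction onto the ball of radius \(b\), which is
\(2\)-Lipschitz, we make the extension bounded. By \((\mathrm A_\theta)\), it is
within \(\eta\) of a \(\theta\)-H\"older map. This contradicts the choice of
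\((F_k,\phi_k)\) for large \(k\).
\end{proof}

For a positive element \(u\) of a Banach lattice, let
\[
 T_u(y)=(y\wedge u)\vee(-u).
\]
Then \(T_u\circ T_u=T_u\) and \(|T_uy-T_uy'|\leq\min\{|y-y'|,2u\}\). We also need
a scalar estimate. If \(c_1,\ldots,c_n\in\R\), \(c=(\sum_jc_j^2)^{1/2}\), and
\(\lambda>0\), then
\begin{equation}\label{eq:tail}
 \Big(\E\Big(\Big|\sum_{j=1}^n\eps_jc_j\Big|-\lambda c\Big)_+^2\Big)^{1/2}
 \leq\frac c{2\lambda}.
\end{equation}
For \(c>0\), this follows from \((|x|-\lambda c)_+\leq x^2/(4\lambda c)\) and
\(\E(\sum_j\eps_jc_j)^4\leq3c^4\).

The Rademacher projection need not be bounded for \(Y\)-valued functions. The
next lemma replaces it by a truncated version. As in \cite{CWX2026}, the point
is to combine Bessel's inequality with the fact that the second moment of a
bounded variable is controlled by its first moment. Let \(\eps^{(j)}\) denote
\(\eps\) with its \(j\)-th sign reversed.

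\begin{lemma}\label{lem:recovery}
Let \(y_1,\ldots,y_n\in Y\), \(G:\{-1,1\}^n\to Y\), and \(\lambda>0\). Put
\[
 s=\Big(\sum_{j=1}^ny_j^2\Big)^{1/2},\qquad
 S(\eps)=\sum_{j=1}^n\eps_jy_j,\qquad
 T=T_{\lambda s},\qquad
 \delta=\E\norm{TG(\eps)-TS(\eps)}.
\]
Then the vectors \(w_j=\E[\eps_jTG(\eps)]\) satisfy
\begin{align}
 \norm{w_j}&\leq\tfrac12\,\E\big\|G(\eps)-G(\eps^{(j)})\big\|,
 \label{eq:wj}\\
 \Big\|\Big(\sum_{j=1}^n(y_j-w_j)^2\Big)^{1/2}\Big\|
 &\leq\frac{\norm{s}}{2\lambda}+\big(2\lambda\norm{s}\delta\big)^{1/2}.
 \label{eq:recovery}
\end{align}
\end{lemma}

\begin{proof}
We have \(w_j=\frac12\E[\eps_j(TG(\eps)-TG(\eps^{(j)}))]\), and \(T\) is
\(1\)-Lipschitz. This gives \eqref{eq:wj}.

For \eqref{eq:recovery}, we may assume that \(s\neq0\) and compute pointwise in
\(I_s\), which contains the values of \(S\), \(TS\), and \(TG\). Since
\(y_j-w_j=\E[\eps_j(S-TG)]\), Bessel's inequality gives
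\[
 \Big(\sum_{j=1}^n(y_j-w_j)^2\Big)^{1/2}
 \leq\big(\E(S-TS)^2\big)^{1/2}+\big(\E(TS-TG)^2\big)^{1/2}.
\]
By \eqref{eq:tail}, the first term on the right is at most \(s/(2\lambda)\).
Since \(|TS-TG|\leq2\lambda s\), the second is at most
\((2\lambda s\,\E|TS-TG|)^{1/2}\). For \(x,x'\geq0\) in \(Y\), the inequalities
\(2(xx')^{1/2}\leq cx+x'/c\), \(c>0\), imply
\(\|(xx')^{1/2}\|\leq(\norm{x}\norm{x'})^{1/2}\). Taking norms now proves
\eqref{eq:recovery}.
\end{proof}

Both constructions below use Dvoretzky's theorem: if \(E\) is a
finite-dimensional Hilbert space and \(W\) is an infinite-dimensional Banach
space, then there is a linear map \(J:E\to W\) with
\(\norm{h}\leq\norm{Jh}\leq2\norm{h}\) for all \(h\in E\). The first
construction requires no order structure on \(X\).

\begin{lemma}\label{lem:cotype-necessary}
Let \(2\leq q<\infty\). If \(X\) is infinite-dimensional and \((X,Y)\) has
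property \((\mathrm A_{2/q})\), then \(Y\) has cotype \(q\).
\end{lemma}

\begin{proof}
By (L3), \(Y\) is \(r\)-concave with some constant \(M\geq1\), where
\(2\leq r<\infty\). Let \(L\) be given by Lemma~\ref{lem:uniform} for
\[
 \theta=2/q,\qquad\gamma=2/r,\qquad b=4M,\qquad\eta=1/64.
\]
Let \(\kappa_n\) be the best constant in \eqref{eq:Kq} for sequences of length
\(n\). It is at most \(n^{1/q}\), and hence finite. We will show that
\(\kappa_n\leq4L\) for all \(n\), which suffices by (L2).

Take \(y_1,\ldots,y_n\in Y\) whose square function \(s\) has norm \(1\), and
identify \(I_s\) with \(C(\Omega)\). For \(h_1,\ldots,h_k\in C(\Omega)\),
\[
 \Big(\sum_{i=1}^k\norm{h_i}_Y^r\Big)^{1/r}
 \leq M\,\Big\|\Big(\sum_{i=1}^k|h_i|^r\Big)^{1/r}\Big\|_\infty.
\]
By Pietsch's domination theorem for operators on \(C(\Omega)\)
\cite[Chapter~2]{DJT1995}, there is a probability measure \(\mu\) on \(\Omega\)
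such that \(\norm{h}_Y\leq M\norm{h}_{L_r(\mu)}\) for all \(h\in C(\Omega)\). In
particular, \(\norm{\cdot}_{L_2(\mu)}\) is a norm on \(C(\Omega)\). Since
\(s=1\) on \(\Omega\),
\begin{equation}\label{eq:trace}
 \sum_{j=1}^n\norm{y_j}_{L_2(\mu)}^2=1.
\end{equation}
For \(T=T_{2s}\) and \(h,h'\in C(\Omega)\), the bound
\(|Th-Th'|\leq\min\{|h-h'|,4\}\) gives
\begin{equation}\label{eq:T-Holder}
 \norm{Th-Th'}_Y\leq M\norm{Th-Th'}_{L_r(\mu)}
 \leq4M\norm{h-h'}_{L_2(\mu)}^{2/r}.
\end{equation}

Let \(J\) be a Dvoretzky embedding into \(X\) of the span of the \(y_j\),
equipped with the norm of \(L_2(\mu)\). With \(S(\eps)=\sum_j\eps_jy_j\), define
\[
 \phi\big(JS(\eps)\big)=TS(\eps)\qquad(\eps\in\{-1,1\}^n).
\]
This map is bounded by \(2\), and by \eqref{eq:T-Holder} it is
\(2/r\)-H\"older with constant \(4M\). Let \(g\) be the approximation provided
by Lemma~\ref{lem:uniform}, and put \(G(\eps)=g(JS(\eps))\).

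Apply Lemma~\ref{lem:recovery} with \(\lambda=2\). Since \(T\) is
\(1\)-Lipschitz and fixes \(TS\), we have
\(\delta\leq\E\norm{G-TS}\leq1/64\). Thus \eqref{eq:recovery} gives
\[
 \Big(\sum_{j=1}^n\norm{y_j-w_j}^q\Big)^{1/q}
 \leq\kappa_n\Big(\frac14+\frac14\Big)=\frac{\kappa_n}2.
\]
On the other hand, \eqref{eq:wj} gives
\[
 \norm{w_j}\leq\frac L2\norm{2Jy_j}_X^{2/q}
 \leq2L\norm{y_j}_{L_2(\mu)}^{2/q}.
\]
By \eqref{eq:trace}, it follows that \((\sum_j\norm{w_j}^q)^{1/q}\leq2L\).
Therefore
\[
 \Big(\sum_{j=1}^n\norm{y_j}^q\Big)^{1/q}\leq2L+\frac{\kappa_n}2.
\]
Taking the supremum over \(y_1,\ldots,y_n\) gives
\(\kappa_n\leq2L+\kappa_n/2\), so \(\kappa_n\leq4L\).
\end{proof}

In the second construction the Euclidean space is placed in the target.

\begin{lemma}\label{lem:type-necessary}
Let \(X\) be a nonzero Banach lattice, and let \(Y\) be an infinite-dimensional
Banach lattice of cotype \(2\). If \((X,Y)\) has property \((\mathrm A_1)\),
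then \(X\) has type \(2\).
\end{lemma}

\begin{proof}
Put \(K=K_2(Y)\) and \(\tau=1152K^3\). Let \(L\) be given by
Lemma~\ref{lem:uniform} for
\[
 \theta=1,\qquad\gamma=1/2,\qquad b=2\tau,\qquad\eta=1/\tau.
\]
Let \(W\) be any Banach lattice and let \(z_1,\ldots,z_n\in W\). Suppose that
there is a linear map \(U\) from their span into \(X\) with
\(\norm{z}\leq\norm{Uz}\leq2\norm{z}\). We claim that
\begin{equation}\label{eq:two-convex}
 \Big\|\Big(\sum_{j=1}^nz_j^2\Big)^{1/2}\Big\|_W
 \leq4L\Big(\sum_{j=1}^n\norm{z_j}_W^2\Big)^{1/2}.
\end{equation}

We may assume that \(\sigma=(\sum_jz_j^2)^{1/2}\) has norm \(1\). Choose a
positive functional of norm \(1\) on \(W\) that takes the value \(1\) at
\(\sigma\). On \(I_\sigma=C(\Omega)\) it is given by a probability measure
\(\nu\), and
\[
 \norm{h}_{L_1(\nu)}\leq\norm{h}_W\quad(h\in C(\Omega)),
 \qquad
 \sum_{j=1}^n\norm{z_j}_{L_2(\nu)}^2=1.
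\]
Put \(R(\eps)=\sum_j\eps_jz_j\). Let \(J\) be a Dvoretzky embedding into \(Y\)
of the subspace of \(L_2(\nu)\) spanned by the \(z_j\) and the finitely many
functions \(T_{\tau\sigma}R(\eps)\). Define
\[
 \phi\big(UR(\eps)\big)=JT_{\tau\sigma}R(\eps)\qquad(\eps\in\{-1,1\}^n).
\]
This map is bounded by \(2\tau\). For \(h,h'\in C(\Omega)\),
\[
 \norm{T_{\tau\sigma}h-T_{\tau\sigma}h'}_{L_2(\nu)}^2
 \leq2\tau\norm{h-h'}_{L_1(\nu)}\leq2\tau\norm{h-h'}_W.
\]
Hence \(\phi\) is \(1/2\)-H\"older with constant \(2\sqrt{2\tau}\leq2\tau\). Let
\(g\) be the \(L\)-Lipschitz approximation provided by
Lemma~\ref{lem:uniform}, and put \(G(\eps)=g(UR(\eps))\).

We apply Lemma~\ref{lem:recovery} to \(G\) and the vectors \(y_j=Jz_j\), with
\(\lambda=6K\). Here \(S=JR\) and \(\sum_j\norm{y_j}^2\geq1\). By (L2),
\[
 \norm{s}\leq\sqrt2\,\E\norm{JR}
 \leq2\sqrt2\,\big(\E\norm{R}_{L_2(\nu)}^2\big)^{1/2}<3.
\]
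By \eqref{eq:tail}, integrated with respect to \(\nu\),
\[
 \delta\leq\E\norm{G-S}
 \leq\frac1\tau+2\,\E\norm{R-T_{\tau\sigma}R}_{L_2(\nu)}\leq\frac2\tau.
\]
Thus \eqref{eq:Kq} and \eqref{eq:recovery} give
\[
 \Big(\sum_{j=1}^n\norm{y_j-w_j}^2\Big)^{1/2}
 \leq K\Big(\frac3{12K}+\Big(\frac{72K}\tau\Big)^{1/2}\Big)=\frac12.
\]
By \eqref{eq:wj}, \(\norm{w_j}\leq L\norm{Uz_j}\leq2L\norm{z_j}_W\).
Consequently,
\[
 1\leq\Big(\sum_{j=1}^n\norm{y_j}^2\Big)^{1/2}
 \leq2L\Big(\sum_{j=1}^n\norm{z_j}_W^2\Big)^{1/2}+\frac12,
\]
which proves \eqref{eq:two-convex}.

For the unit vectors of \(W=\ell_1^n\), inequality \eqref{eq:two-convex} reads
\(n\leq4L\sqrt n\). So \(X\) contains no \(2\)-isomorphic copy of \(\ell_1^n\)
when \(n>16L^2\). The Maurey--Pisier theorem \cite{MP1976} says that a space
without finite cotype contains \(2\)-isomorphic copies of every
\(\ell_\infty^N\). Since \(\ell_1^n\) embeds isometrically into
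\(\ell_\infty^{2^n}\), we conclude that \(X\) has finite cotype. Now take
\(W=X\) and let \(U\) be the inclusion. Then \eqref{eq:two-convex} and (L2) show
that \(X\) has type \(2\).
\end{proof}

\subsection{The characterizations}

\begin{proof}[Proof of Theorem~\ref{thm:cotype}]
The bound \eqref{eq:main-bound} has been proved. Together with (L2), it gives
(i)\(\Rightarrow\)(ii). Since \(M_2(\ell_2)=1\) \cite{Ball1992}, estimate
\eqref{eq:extension} with \(p=2\) gives (ii)\(\Rightarrow\)(iii). The
implication (iii)\(\Rightarrow\)(iv) is Lemma~\ref{lem:net}, and
(iv)\(\Rightarrow\)(i) is Lemma~\ref{lem:cotype-necessary}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Assume (a). A Banach space whose modulus of smoothness has power type \(2\) has
Markov type \(2\) \cite{NPSS2006}, so \(M_2(X)<\infty\) by (L4). Also
\(N_2(Y)<\infty\) by Theorem~\ref{thm:cotype}. Hence \eqref{eq:extension} gives
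(b). Lemma~\ref{lem:net} shows that (b) implies (c). If (c) holds, then \(Y\)
has cotype \(2\) by Lemma~\ref{lem:cotype-necessary}, and therefore \(X\) has
type \(2\) by Lemma~\ref{lem:type-necessary}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
Part (1) follows from \eqref{eq:extension} and \eqref{eq:main-bound}. For (2),
Minkowski's inequality gives \(K_2(L_p)=1\) when \(1\leq p\leq2\), and
\(M_2(L_r)\leq4\sqrt{r-1}\) by \cite{NPSS2006}; now apply (1).

In (3), a space isomorphic to a Hilbert space has \(\ee(Y,Y)<\infty\) by
Kirszbraun's theorem. For the converse we may assume that \(Y\) is
infinite-dimensional. Theorem~\ref{thm:pairs} then shows that \(Y\) has both
type \(2\) and cotype \(2\), so it is isomorphic to a Hilbert space by
Kwapie\'n's theorem \cite{Kwapien1972}.
\end{proof}

\end{document}
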